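\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\Sph}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\K}{\mathcal K}
\newcommand{\Pol}{\mathcal P}
\newcommand{\D}{\mathcal D}
\newcommand{\bL}{\mathbf L}
\newcommand{\bE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\DeclareMathOperator{\Tr}{Tr}
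\DeclareMathOperator{\WF}{WF_A}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[Expansion of the fundamental solution of a sub-Laplacian]{Convergence and divergence of the expansion of the fundamental solution of a sub-Laplacian with analytic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L=\sum X_i^2+\sum b_iX_i+c$ be a H\"ormander operator with analytic coefficients. At a regular point its fundamental solution has an asymptotic expansion in homogeneous terms, which converges when $L$ is elliptic by a theorem of John. We determine exactly when this theorem survives the loss of ellipticity. If the distribution spanned by the $X_i$ is fat, the expansion always converges. In every other case it diverges factorially for a generic analytic $c$.

We also prove that a sub-Laplacian on a Carnot group is analytic hypoelliptic if and only if the group is abelian or a M\'etivier group of step two. This answers, for sub-Laplacians, a question going back to Helffer and Rothschild.

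The proofs rest on a microlocal construction of fundamental solutions depending analytically on the scale, and on a trace formula which produces nonlinear eigenvalues from the positivity of the heat kernel.
\end{abstract}

\maketitle

\section{Introduction}

For $n\ge2$, let $X_1,\dots,X_m$ be linearly independent real analytic vector fields near the origin of $\R^n$, and let
\begin{equation*}
L\defeq\sum_{1\le i\le m}X_i^2+\sum_{1\le i\le m}b_iX_i+c,
\end{equation*}
where $b_i,c$ are real analytic. Denote by $\D^j(x)$ the span at $x$ of the commutators of the $X_i$ of length at most $j$. We assume H\"ormander's condition, that is, $\D^s(0)=\R^n$ for some (minimal) $s$. We also assume that the origin is \emph{regular}, meaning that each $\dim\D^j$ is constant near it; regular points form an open dense set. The case $m=n$ is that of a general second-order elliptic operator.

A \emph{fundamental solution} is a distribution $u$ with $Lu=\delta$ near the origin. By \cite{Hormander67}, two of them differ by a smooth function. To describe their common singularity we fix analytic privileged coordinates \cite{Bellaiche}. The coordinates have integer weights $1=w_1\le\dots\le w_n=s$, and homogeneity always refers to the dilations $D_\lambda x\defeq(\lambda^{w_1}x_1,\dots,\lambda^{w_n}x_n)$. Each $X_i$ is the sum of a field $\hat X_i$, homogeneous of degree $-1$, and of terms of higher degree. The $\hat X_i$ are left-invariant for a polynomial group law on $\R^n$. The resulting Carnot group $\G$ has Lie algebra $\g=\g_1\oplus\dots\oplus\g_s$, with $\g_j\simeq\D^j(0)/\D^{j-1}(0)$. We set
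\begin{equation*}
Q\defeq\sum_i w_i,\qquad \rho(x)\defeq\Big(\sum_i x_i^{2s!/w_i}\Big)^{1/(2s!)},\qquad \Sph\defeq\{\rho=1\}.
\end{equation*}

Every fundamental solution has an asymptotic expansion (see Proposition~\ref{prop:asymptotic})
\begin{equation}\label{eq:ansatz}
u\sim\sum_{\ell\ge0}u_\ell,\qquad u_\ell=\hat u_\ell+v_\ell\log\rho,
\end{equation}
where $\hat u_\ell$ is smooth outside the origin, $v_\ell$ is a polynomial, and both are homogeneous of degree $\ell+2-Q$. Put $\|u_\ell\|\defeq\sup_\Sph|\hat u_\ell|+\sup_\Sph|v_\ell|$. We say that the expansion \emph{converges} if $\|u_\ell\|\le C^{\ell+1}$ for some $C$. By homogeneity, this is equivalent to locally uniform convergence of the series in some punctured neighbourhood of the origin.

Does the expansion converge? For elliptic operators the answer is classical. It goes back to Hadamard, Kodaira \cite{Kodaira} and John, and Franceschini and Glaudo found the optimal form of the terms.

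\begin{theorem}[\cite{John,FG}]\label{thm:john}
If $m=n$, then the expansion \eqref{eq:ansatz} converges. If moreover $X_i(0)=\partial_i$, one can choose $u$ so that $|x|^{n-2+2\ell}\hat u_\ell$ is a homogeneous polynomial of degree $3\ell$ for every $\ell$.
\end{theorem}

Without ellipticity, expansions such as \eqref{eq:ansatz} are well understood as \emph{asymptotic} series, see for instance \cite{BealsGreiner,vEY}. To our knowledge their convergence has been studied only for contact distributions, through Geller's analytic calculus on the Heisenberg group \cite{Geller}. We show that convergence is governed by the following condition.

\begin{definition}
The distribution $\D^1$ is \emph{fat} at the origin if the matrix $\big(\xi([X_i,X_j](0))\big)_{i,j}$ is invertible for every covector $\xi\ne0$ which annihilates $\D^1(0)$.
\end{definition}

Fatness depends only on $\G$. It holds exactly when $\G$ is abelian or a \emph{M\'etivier group}, i.e., $s=2$ and the form $\kappa([\cdot,\cdot])$ is nondegenerate on $\g_1$ for every nonzero $\kappa\in\g_2^*$. In both cases we call $\G$ fat. Contact and quaternionic contact distributions are fat; quasi-contact and Engel distributions are not.

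Our first two results together say that John's theorem holds for all operators with a given distribution if and only if that distribution is fat.

\begin{theorem}\label{thm:convergence}
Assume that $\D^1$ is fat at the origin and let $u$ be any fundamental solution of $L$. There are $r_0>0$, an analytic function $v$ with $Lv=0$, and an analytic function $F$ on $(-r_0,r_0)\times\Sph$ such that
\begin{equation}\label{eq:main}
u(x)=\rho^{2-Q}F(\rho,D_{1/\rho}x)+v(x)\log\rho\qquad\text{for }0<\rho=\rho(x)<r_0.
\end{equation}
In particular the terms $u_\ell$ are analytic outside the origin, and the expansion \eqref{eq:ansatz} converges to $u$.
\end{theorem}

For $r>0$, let $\mathcal B_r$ be the Banach algebra of real power series $V=\sum V_\beta x^\beta$ with $\|V\|_r\defeq\sum|V_\beta|r^{|\beta|}<\infty$.

\begin{theorem}\label{thm:divergence}
Assume that $\D^1$ is not fat at the origin and let $r>0$. There are $c_0>0$ and a dense $G_\delta$ subset of $\mathcal B_r$ such that, for $V$ in this subset, the terms of every fundamental solution of $L-V$ satisfy
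\begin{equation*}
\|u_\ell\|\ge c_0^{\,\ell}\sqrt{\ell!}\qquad\text{for infinitely many }\ell.
\end{equation*}
This remains true if an arbitrary homogeneous polynomial of degree $\ell+2-Q$ is added to each $u_\ell$.
\end{theorem}

\begin{remark}
Some genericity is necessary. The operator $L_0\defeq\sum\hat X_i^2$ has a fundamental solution $\Gamma$ whose expansion consists of a single term, whether or not $\Gamma$ is analytic outside the origin. For the same reason, divergence is not a restatement of the failure of analytic hypoellipticity.
\end{remark}

The two phenomena are nevertheless related, and the proof of Theorem~\ref{thm:divergence} leads to an old problem: on which Carnot groups is $L_0$ analytic hypoelliptic? In step two, this happens exactly on M\'etivier groups \cite{Metivier80,Helffer}. In higher step, Helffer \cite{Helffer} related the question to nonlinear eigenvalue problems. These were solved for the Engel group by Pham The Lai and Robert \cite{PR}, and for other families in \cite{Christ,CHL,HRW}. The expectation that no further analytic hypoelliptic examples exist goes back to Helffer and to Rothschild \cite{Rothschild}, see also \cite[Section 5.10]{BLU}. As far as we know it has remained open, also for sub-Laplacians. We confirm it for them.

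\begin{theorem}\label{thm:carnot}
Let $L_0$ be any sub-Laplacian on any Carnot group $\G$. The following are equivalent:
\begin{enumerate}
\item $L_0$ is analytic hypoelliptic;
\item its homogeneous fundamental solution $\Gamma$ is analytic outside the origin;
\item $\G$ is abelian or a M\'etivier group.
\end{enumerate}
\end{theorem}

\begin{remark}
The new case is that of a group of step at least three whose step-two quotient is a M\'etivier group. Such a group has no Engel quotient unless $m=2$; an example is the complex Engel group. We do not treat homogeneous operators other than sub-Laplacians, and Theorems~\ref{thm:convergence} and~\ref{thm:divergence} say nothing about points which are not regular.
\end{remark}

\subsection{Outline of the proof}
The construction in \cite{FG} relies on the decomposition in spherical harmonics, for which we have no substitute. We work instead with the rescaled operators $L^\lambda$, which interpolate between $L^0=L_0$ and $L^1=L$. Convergence amounts to finding a family of fundamental solutions which is analytic in $\lambda$ at $\lambda=0$ and homogeneous up to a logarithm. Reading an expansion off an almost homogeneous family is the point of view of \cite{vEY} in the smooth category.

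The difficulty is that the distribution moves with $\lambda$, so $L^\lambda$ is not a small perturbation of $L_0$. For contact distributions Darboux's theorem removes the problem, but in higher corank there is no such normal form. We therefore regard $\lambda$ as a new variable. The resulting operator is not hypoelliptic, but the analytic singularities of its fundamental solution lie in two disjoint conic sets. One of them can be discarded.

For the divergence we look at the first variation $L_0^{-1}(W\Gamma)$ of the fundamental solution with respect to a polynomial potential $W\ge0$. If $W$ is invariant under a one-parameter subgroup, then along this subgroup the variation behaves as a positive definite function. Thus a suitable finite difference of it is a weighted $L^2$ norm of a finite difference of $\Gamma$. This norm is huge as soon as there is an $L_0$-harmonic function which oscillates along the subgroup and grows at most exponentially.

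The core of the paper is the construction of such a function on every group which is not fat (Proposition~\ref{prop:psi}). One has to find $\zeta\in\C$ for which a magnetic Schr\"odinger operator $H(\zeta)$, quadratic in $\zeta$, has a kernel. As in \cite{PR,CHL,HRW}, we use that otherwise certain traces vanish; more precisely, $\log\det H(\zeta)$ would be a polynomial. The new point is to take the Fourier transform in $\zeta$. It turns out to be an oscillatory integral of the heat kernel of $\G$, and at small scales the oscillation disappears. Since the heat kernel is positive, the integral cannot vanish.

\subsection{On the sub-Laplacian of a volume form}\label{sec:volume}
The potential in Theorem~\ref{thm:divergence} can be traded for a geometric datum. Given an analytic volume form $\omega$, let $\Delta_\omega\defeq\sum X_i^2+\sum(\operatorname{div}_\omega X_i)X_i$ be the sub-Laplacian of the metric for which the $X_i$ are orthonormal.

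\begin{corollary}
The distribution is fat at the origin if and only if, for every germ of analytic volume form $\omega$, the operator $\Delta_\omega$ has a fundamental solution with a convergent expansion.
\end{corollary}

\begin{proof}
One implication is Theorem~\ref{thm:convergence}. For the other, fix $\omega$ and take $V$ from Theorem~\ref{thm:divergence} applied to $L=\Delta_\omega$. The Cauchy--Kowalewski theorem gives an analytic $h$ with $h(0)=1$ and $(\Delta_\omega-V)h=0$. Then $(\Delta_\omega-V)(hu)=h\Delta_{h^2\omega}u$. Multiplication by $h$ preserves convergence, so no fundamental solution of $\Delta_{h^2\omega}$ has a convergent expansion.
\end{proof}

\section{Homogeneous decomposition}\label{sec:homogeneous}

We write $\langle\beta\rangle\defeq\sum w_i\beta_i$ for the degree of $x^\beta$, and $E\defeq\sum w_ix_i\partial_i$ for the Euler field. Expanding the coefficients in Taylor series we have $L=\sum_{j\ge0}L_j$, where $L_j$ has polynomial coefficients and raises the homogeneity by $j-2$. The first term is $L_0=\sum\hat X_i^2$.

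Lebesgue measure is a Haar measure on $\G$, and $L_0$ is symmetric. By \cite{Folland}, $L_0$ has a fundamental solution $\Gamma$ which is smooth outside the origin and homogeneous of degree $2-Q$ (with the usual logarithm if $Q=2$). For $f\in L^1$ with compact support, the function $(f*\Gamma)(x)\defeq\int f(g)\Gamma(g^{-1}x)\,dg$ solves $L_0(f*\Gamma)=f$. For $\varphi\in C_c^\infty$ one has $\varphi=(L_0\varphi)*\Gamma$. Hypoellipticity and left-invariance give the interior estimate
\begin{equation}\label{eq:interior}
|\hat X_i\psi(g)|\le C\sup_{\rho(g')\le1}|\psi(gg')|\qquad\text{whenever }L_0\psi=0\text{ on }\G.
\end{equation}

\begin{definition}
For $\nu\in\Z$, let $\Pol_\nu$ be the space of $\nu$-homogeneous polynomials (trivial if $\nu<0$). Let $\K_\nu$ be the space of functions $f=\hat f+v\log\rho$, where $v\in\Pol_\nu$ and $\hat f\in C^\infty(\R^n\setminus\{0\})$ is $\nu$-homogeneous. Equivalently, $f$ is smooth outside the origin and $(E-\nu)f\in\Pol_\nu$. We set
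\begin{equation*}
\|f\|\defeq\sup_\Sph|\hat f|+\sup_\Sph|v|,\qquad \|f\|_*\defeq\inf_{p\in\Pol_\nu}\|f+p\|.
\end{equation*}
\end{definition}

For $\nu>-Q$ the elements of $\K_\nu$ are locally integrable. The operator $L_j$ maps $\K_\nu$ to $\K_{\nu+j-2}$. If both degrees exceed $-Q$, its pointwise and distributional actions agree, because a distribution supported at the origin is a sum of homogeneous distributions of degree at most $-Q$.

\begin{lemma}\label{lem:inverse}
Let $\nu>-Q$. The map $L_0\colon\K_{\nu+2}\to\K_\nu$ is onto, and it induces a bijection $\K_{\nu+2}/\Pol_{\nu+2}\to\K_\nu/\Pol_\nu$.
\end{lemma}

\begin{proof}
An element $f\in\K_\nu$ which is smooth at the origin is a polynomial. Indeed, the Taylor component of degree $\nu$ of $(E-\nu)f$ vanishes, so $f$ is smooth and homogeneous. Together with hypoellipticity, this gives injectivity on the quotients.

Let $g\in\K_\nu$, let $\chi\in C_c^\infty$ equal $1$ near the origin, and set $f\defeq(\chi g)*\Gamma$ and $w\defeq(E-\nu-2)f$. Since $L_0w=(E-\nu)(\chi g)$ is smooth, $w$ is smooth. Denote by $w_j\in\Pol_j$ its Taylor components. The function
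\begin{equation*}
h(x)\defeq\sum_{j<\nu+2}\frac{w_j(x)}{j-\nu-2}+\int_0^1\lambda^{-\nu-3}\Big(w-\sum_{j\le\nu+2}w_j\Big)(D_\lambda x)\,d\lambda
\end{equation*}
is smooth and solves $(E-\nu-2)h=w-w_{\nu+2}$. Hence $f-h\in\K_{\nu+2}$. Moreover $L_0(f-h)-g\in\K_\nu$ is smooth at the origin, so it is a polynomial $q\in\Pol_\nu$. Finally, $q=L_0p$, where $p$ is the Taylor component of degree $\nu+2$ of $(\chi q)*\Gamma$.
\end{proof}

\begin{proposition}\label{prop:asymptotic}
There are $u_\ell\in\K_{\ell+2-Q}$ such that
\begin{equation}\label{eq:recursion}
u_0=\Gamma,\qquad L_0u_\ell=-\sum_{1\le j\le\ell}L_ju_{\ell-j}\quad\text{for }\ell\ge1.
\end{equation}
The class of $u_\ell$ modulo polynomials is unique. When $X_i$ and $b_i$ are fixed, it is a polynomial function of finitely many Taylor coefficients of $c$.

Every fundamental solution $u$ is locally integrable. After adding to each $u_\ell$ a suitable element of $\Pol_{\ell+2-Q}$, one has $u-\sum_{\ell\le N}u_\ell=o(\rho^{N+2-Q})$ for all $N$.
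\end{proposition}

\begin{proof}
The first assertions follow from Lemma~\ref{lem:inverse} by induction. Let $u$ be a fundamental solution and $R_N\defeq u-\sum_{\ell\le N}u_\ell$. By \eqref{eq:recursion},
\begin{equation*}
LR_N=-\sum_{\ell\le N}\Big(L-\sum_{j\le N-\ell}L_j\Big)u_\ell.
\end{equation*}
The derivative $\partial^\beta$ of the right-hand side is $O(\rho^{N+1-Q-\langle\beta\rangle}|\log\rho|)$. So, given $k$, this function is $C^k$ for $N$ large. By the subelliptic estimates of \cite{Hormander67}, the same is true for $R_N$. Since $R_N-R_{N+1}=u_{N+1}$, the Taylor component of $R_N$ of degree $\ell+2-Q$ is independent of $N$ for $N$ large. Adding it to $u_\ell$ gives the claim.
\end{proof}

The terms of such an expansion are clearly determined by $u$.

\section{Analytic dependence on the scale}\label{sec:scale}

In this section $\D^1$ is fat at the origin. We denote by $\WF$ the analytic wave front set and use the following two results.

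\begin{theorem}[\cite{Treves,Metivier81}; see also \cite{Tartakoff,Sjostrand}]\label{thm:micro}
Let $P=\sum Z_i^2+\sum\beta_iZ_i+\gamma$, where the $Z_i$ are real analytic vector fields and $\beta_i,\gamma$ are analytic functions. Let $\theta$ be a nonzero covector. Assume that either $\theta(Z_i)\neq0$ for some $i$, or the matrix $(\theta([Z_i,Z_j]))_{i,j}$ is invertible. Then $\theta\notin\WF(Pf)$ implies $\theta\notin\WF(f)$, for every distribution $f$.
\end{theorem}

In the first case $P$ is elliptic at $\theta$. In the second, near $\theta$ the characteristic set is a symplectic analytic manifold, the principal symbol vanishes on it exactly to second order, and the subprincipal symbol vanishes on it. Thus $P$ is hypoelliptic at $\theta$ with loss of one derivative, which is the setting of the microlocal theorems of Treves and M\'etivier.

\begin{theorem}[{\cite[Corollary 8.4.13]{HormanderI}}]\label{thm:split}
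If the closed cones $\mathcal C_1,\mathcal C_2$ cover $\R^N\setminus\{0\}$, then every $f\in\mathcal S'(\R^N)$ can be written as $f_1+f_2$ with $\WF(f_j)\subseteq\WF(f)\cap(\R^N\times\mathcal C_j)$.
\end{theorem}

Define $X_i^\lambda$ by $X_i^\lambda(f\circ D_\lambda)=\lambda(X_if)\circ D_\lambda$, and set
\begin{equation*}
L^\lambda\defeq\sum_i(X_i^\lambda)^2+\lambda\sum_i(b_i\circ D_\lambda)X_i^\lambda+\lambda^2\,c\circ D_\lambda=\sum_{j\ge0}\lambda^jL_j.
\end{equation*}
The coefficients are analytic in $(x,\lambda)$ near $(0,0)$, and $X_i^0=\hat X_i$. We write $\bL$ for $L^\lambda$ seen as an operator on $\R^{n+1}$, and $(\xi,\sigma)$ for the variables dual to $(x,\lambda)$. With $\bE\defeq E-\lambda\partial_\lambda$ we have
\begin{equation}\label{eq:commute}
\bL\bE=(\bE+2)\bL,\qquad(\bE+Q)(\delta\otimes1)=0.
\end{equation}
By fatness and compactness, the hypothesis of Theorem~\ref{thm:micro} holds for $\bL$ at every covector with $\xi\ne0$ based near $(0,0)$. We put
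\begin{equation*}
\Lambda\defeq\WF(\delta\otimes1)=\{x=0,\ \sigma=0,\ \xi\ne0\}.
\end{equation*}

\begin{lemma}\label{lem:family}
Near $(0,0)$ there is a real distribution $G$ with $\bL G=\delta\otimes1$ and $\WF(G)\subseteq\Lambda$.
\end{lemma}

\begin{proof}
We first find some solution. Write the transpose of $L^\lambda$ as $A^\lambda+c^\lambda$, where $A^\lambda$ is degenerate elliptic without zero-order term. Since $\sum_i(\hat X_ix_1)^2>0$ at the origin, there is $c_1>0$ such that $A^\lambda(x_1^2)\ge c_1$ for $|x|,|\lambda|<r$, if $r$ is small. Let $\varphi\in C_c^\infty(\{|x|<r\})$ be real and let $M>\sup|A^\lambda\varphi|$. The functions $\pm\varphi+Mx_1^2/c_1$ have no interior maximum, so $\sup|\varphi|\le Mr^2/c_1$. For $r$ small the term $c^\lambda$ can be absorbed, and we get $\sup|\varphi|\le C\sup|(L^\lambda)^t\varphi|$ uniformly in $\lambda$. Hence
\begin{equation*}
\Big|\int\varphi(0,\lambda)\,d\lambda\Big|\le C\sup|\bL^t\varphi|
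\end{equation*}
for all test functions $\varphi(x,\lambda)$ supported near $(0,0)$. By the Hahn--Banach theorem there is a finite measure $G_0$, which we may take with compact support, such that $\bL G_0=\delta\otimes1$ near $(0,0)$.

From now on everything is restricted to a small neighbourhood of $(0,0)$. Theorem~\ref{thm:micro} gives $\WF(G_0)\subseteq\Lambda\cup\{\xi=0\}$. Apply Theorem~\ref{thm:split} with the cones $\{|\sigma|\le|\xi|\}$ and $\{|\sigma|\ge|\xi|\}$. We obtain $G_0=G_1+G_2$ with
\begin{equation*}
\WF(G_1)\subseteq\Lambda,\qquad\WF(G_2)\subseteq\{\xi=0\}.
\end{equation*}
The analytic wave front set of $\bL G_1-\delta\otimes1=-\bL G_2$ lies in both these sets, so it is empty. The hyperplane $\{x_1=0\}$ is noncharacteristic, hence by the Cauchy--Kowalewski theorem this analytic function equals $\bL h$ with $h$ analytic. Take $G\defeq\operatorname{Re}(G_1-h)$.
\end{proof}

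The family can be corrected so as to be homogeneous up to an analytic term of a very special form.

\begin{proposition}\label{prop:family}
There are a distribution $U$ near $(0,0)\in\R^{n+1}$ and an analytic function $v$ near $0\in\R^n$ such that $Lv=0$ and
\begin{equation*}
\bL U=\delta\otimes1,\qquad\WF(U)\subseteq\Lambda,\qquad(\bE+Q-2)U=\lambda^{Q-2}v(D_\lambda x).
\end{equation*}
\end{proposition}

\begin{proof}
Let $w\defeq(\bE+Q-2)G$. By \eqref{eq:commute} we have $\bL w=0$. Since $\WF(w)\subseteq\Lambda\subseteq\{\xi\ne0\}$, Theorem~\ref{thm:micro} shows that $w$ is analytic.

For $j\in\Z$, let $w_j$ be the part of the Taylor series of $w$ formed by the monomials $x^\beta\lambda^k$ with $\langle\beta\rangle-k+Q-2=j$. Then $(\bE+Q-2)w_j=jw_j$. As $\bL$ is homogeneous for this grading, $\bL w_j=0$ for each $j$. The power series $h\defeq\sum_{j\ne0}w_j/j$ is dominated by that of $w$, so it converges. It satisfies $\bL h=0$ and $(\bE+Q-2)h=w-w_0$.

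Set $U\defeq G-h$. By its definition, $w_0=\lambda^{Q-2}v(D_\lambda x)$ for a power series $v$. Fixing a small $\lambda>0$, we see that $v$ converges and that $Lv=0$.
\end{proof}

\section{Oscillating harmonic functions on Carnot groups}\label{sec:oscillating}

In this section $\G$ is a Carnot group which is not fat. We drop the hats, writing $L_0=\sum X_i^2$, and endow $\g_1$ with the scalar product for which the $X_i$ are orthonormal. The operator $L_0$ does not depend on the choice of the orthonormal basis. For $Z\in\g$ we denote by $Z_j$ its component in $\g_j$, and for $g=\exp Z$ we write $g_j\defeq Z_j$. Our goal is the following statement.

\begin{proposition}\label{prop:psi}
There are $d\in\{2,3\}$, $Y\in\g_d$, $\eta>0$ and a smooth function $\psi\colon\G\to\C$ such that
\begin{equation}\label{eq:psi}
L_0\psi=0,\qquad\psi(0)=1,\qquad\psi(\exp(tY)g)=e^{it}\psi(g),\qquad|\psi(g)|\le e^{\eta|g_1|}.
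\end{equation}
\end{proposition}

One case is classical \cite{BG,Helffer}. Suppose that $\kappa([\cdot,\cdot])$ is degenerate on $\g_1$ for some nonzero $\kappa\in\g_2^*$. Choose the basis so that this form equals $\sum_{1\le j\le k}a_j\,dx_{2j-1}\wedge dx_{2j}$, with $a_j>0$ and $2k<m$, where $g_1=\sum x_iX_i$. On functions of the form $e^{i\kappa(g_2)}f(x)$, the field $X_i$ acts as $\partial_i+\frac i2\kappa([g_1,X_i])$. Hence
\begin{equation*}
\psi(g)\defeq\exp\Big(i\kappa(g_2)-\sum_j\frac{a_j}4(x_{2j-1}^2+x_{2j}^2)+\Big(\sum_ja_j\Big)^{1/2}x_m\Big)
\end{equation*}
satisfies \eqref{eq:psi}, for any $Y\in\g_2$ with $\kappa(Y)=1$.

In the rest of the section we assume that no such $\kappa$ exists. Equivalently,
\begin{equation}\label{eq:onto}
\ad Z\colon\g_1\to\g_2\ \text{ is onto for every nonzero }Z\in\g_1.
\end{equation}
Since $\G$ is not fat, $s\ge3$. Fix a nonzero $\kappa\in\g^*$ which vanishes on all layers except $\g_3$, and set
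\begin{equation*}
\kk\defeq\{Z\in\g_1:\kappa([Z,\g_2])=0\},\qquad\h\defeq\kk\oplus\g_2\oplus\dots\oplus\g_s,\qquad r\defeq m-\dim\kk.
\end{equation*}
We have $1\le r\le\dim\g_2$, and $\dim\g_2<m$ by \eqref{eq:onto}, because $[Z,Z]=0$. So $\kk\ne0$. Choose the basis so that $X_{r+1},\dots,X_m$ span $\kk$, and identify the span of $X_1,\dots,X_r$ with $\R^r$. Let $y\colon\G\to\R$ be the homomorphism $y(g)\defeq\langle g_1,X_m\rangle$.

\begin{lemma}\label{lem:form}
For $Z\in\kk\setminus\{0\}$, the form $B_Z(x,x')\defeq\kappa([x,[x',Z]])$ is symmetric and nondegenerate on $\R^r$.
\end{lemma}

\begin{proof}
For $x,x'\in\g_1$, the Jacobi identity gives $B_Z(x,x')-B_Z(x',x)=\kappa([[x,x'],Z])=0$. Moreover $B_Z(x,x')=0$ if $x\in\kk$. So if $x\in\R^r$ is in the kernel of $B_Z$ on $\R^r$, then $B_Z(x,\g_1)=0$. By \eqref{eq:onto} this means $\kappa([x,\g_2])=0$. Thus $x\in\kk\cap\R^r=\{0\}$.
\end{proof}

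The ideal $\h$ satisfies $\kappa([\h,\h])=0$ and is maximal among subspaces with this property. Let $\pi$ be the irreducible unitary representation induced by the character $\exp Z\mapsto e^{i\kappa(Z)}$ of $\exp\h$, see \cite{CG}. Concretely, we extend $\phi\in L^2(\R^r)$ to $\G$ by $\tilde\phi(\exp Z\exp x)\defeq e^{i\kappa(Z)}\phi(x)$, for $Z\in\h$ and $x\in\R^r$, and $\pi$ acts by right translations. Then $\pi(X_j)=\partial_j+iA_j(x)$ for $j\le r$, where the $A_j$ are real polynomials. For $Z\in\h$, the operator $-i\pi(Z)$ is the multiplication by
\begin{equation}\label{eq:phase}
\kappa(\Ad_{\exp x}Z)=\kappa(Z_3)+\kappa([x,Z_2])+\tfrac12B_{Z_1}(x,x).
\end{equation}
Put $q_j(x)\defeq\frac12B_{X_j}(x,x)$ for $j>r$, and $q\defeq q_m$. For $\zeta\in\C$ we consider
\begin{equation*}
H(\zeta)\defeq-\sum_{j\le r}(\partial_j+iA_j)^2+\sum_{r<j<m}q_j^2+(q+\zeta)^2.
\end{equation*}

For real $\zeta$ we have $H(\zeta)=-\pi_\zeta(L_0)$, where $\pi_\zeta\defeq e^{i\zeta y}\pi$ is again a unitary representation. This operator is essentially self-adjoint on $C_c^\infty(\R^r)$, and
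\begin{equation*}
e^{-\tau H(\zeta)}=\pi_\zeta(h_\tau)\defeq\int_\G h_\tau(g)\pi_\zeta(g)\,dg.
\end{equation*}
Here $h_\tau=\tau^{-Q/2}h_1\circ D_{1/\sqrt\tau}$ is the heat kernel of $L_0$, which is a positive Schwartz function (see \cite{Folland,VSC}). We denote by $\|\cdot\|_p$ the Schatten norms, and we fix
\begin{equation*}
p\defeq3r+1,\qquad k\defeq2p+2.
\end{equation*}

\begin{lemma}\label{lem:schatten}
The operators $H(\zeta)$, $\zeta\in\R$, are invertible and $\sup_{\zeta\in\R}\|H(\zeta)^{-1/2}\|_p<\infty$. Moreover,
\begin{equation}\label{eq:tracenorm}
\|\pi_\zeta(y^kh_\tau)\|_1\le C\min\{\tau,\tau^{-1}\}\qquad\text{for all }\zeta\in\R,\ \tau>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $P_j\defeq-i\pi_\zeta(X_j)$ and $\phi\in C_c^\infty(\R^r)$, and put $\mathcal E\defeq\langle H(\zeta)\phi,\phi\rangle=\sum_j\|P_j\phi\|^2$. By \eqref{eq:phase}, $i[P_a,P_b]$ is the multiplication by the linear function $l_{ab}(x)\defeq\kappa([x,[X_a,X_b]])$. By the definition of $\kk$, these functions have no common zero in $\R^r\setminus\{0\}$.

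Write $\langle x\rangle\defeq(1+|x|^2)^{1/2}$. The function $\theta\defeq l_{ab}/\langle x\rangle$ is bounded together with its gradient, so
\begin{equation*}
\int\theta\,l_{ab}|\phi|^2=\big|\langle P_b\phi,P_a(\theta\phi)\rangle-\langle P_a\phi,P_b(\theta\phi)\rangle\big|\le C(\mathcal E+\mathcal E^{1/2}\|\phi\|).
\end{equation*}
Summing over $a,b$, we get the same bound for $\int|x|^2\langle x\rangle^{-1}|\phi|^2$. The diamagnetic inequality gives $\|\nabla|\phi|\|^2\le\mathcal E$. Together with the Poincar\'e inequality
\begin{equation*}
\|\phi\|^2\le C\Big(\|\nabla|\phi|\|^2+\int_{|x|\ge1}|\phi|^2\Big),
\end{equation*}
this yields $\|\phi\|^2\le C\mathcal E$. Therefore, with a constant independent of $\zeta$,
\begin{equation*}
H_*\defeq-\sum_{j\le r}(\partial_j+iA_j)^2+\langle x\rangle\le C\,H(\zeta).
\end{equation*}
By the diamagnetic and Golden--Thompson inequalities \cite{AHS},
\begin{equation*}
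\Tr e^{-\tau H_*}\le(4\pi\tau)^{-r/2}\int_{\R^r} e^{-\tau\langle x\rangle}dx\le C\tau^{-3r/2}e^{-\tau/2}.
\end{equation*}
Hence $\Tr H_*^{-p/2}<\infty$, and the first claim follows from the min-max principle.

Let $\tilde L_0$ be the right-invariant sub-Laplacian. For a Schwartz function $f$ and $j\ge p$ we have $\pi_\zeta(f)=H(\zeta)^{-j}\pi_\zeta((-\tilde L_0)^jf)$, so $\|\pi_\zeta(f)\|_1\le C_j\|\tilde L_0^jf\|_{L^1}$. For $f=y^kh_\tau$ the last norm is a multiple of $\tau^{k/2-j}$, by scaling. The choices $j=p$ and $j=p+2$ give \eqref{eq:tracenorm}.
\end{proof}

The next two lemmas compute the same trace in two ways.

\begin{lemma}\label{lem:vanishing}
Suppose that, for every $\zeta\in\C$, the equation $H(\zeta)\phi=0$ has no nonzero distributional solution in $L^2(\R^r)$. Then
\begin{equation}\label{eq:vanishing}
\int_0^\infty\Tr\pi\big(\varphi(y)\,y^kh_\tau\big)\,\frac{d\tau}\tau=0\qquad\text{for every }\varphi\in C_c^\infty(\R).
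\end{equation}
\end{lemma}

\begin{proof}
Fix $\zeta\in\R$. For $a\ge0$ and $\eps\in\C$ put
\begin{equation*}
R_a\defeq(H(\zeta)+a)^{-1},\qquad K_a(\eps)\defeq\big(2\eps(q+\zeta)+\eps^2\big)R_a,
\end{equation*}
so that $(H(\zeta+\eps)+a)R_a=1+K_a(\eps)$. Since $\|(q+\zeta)R_a^{1/2}\|\le1$, Lemma~\ref{lem:schatten} gives
\begin{equation}\label{eq:Kbound}
\|K_a(\eps)\|_p\le C(|\eps|+|\eps|^2)\,\|R_a^{1/2}\|_p.
\end{equation}
We denote by $[\eps^k]$ the coefficient of $\eps^k$ and define
\begin{equation*}
\gamma(a)\defeq[\eps^k]\sum_{k/2\le l\le k}\frac{(-1)^{l+1}}l\Tr K_a(\eps)^l.
\end{equation*}
The traces exist because $k/2>p$. By \eqref{eq:Kbound}, $\gamma(a)\to0$ as $a\to\infty$.

We claim that $\gamma(0)=0$. Consider the regularized determinant $\det_p(1+K_0(\eps))$, see \cite[Chapter 9]{Simon}. It is an entire function of $\eps$, bounded by $\exp(C\|K_0(\eps)\|_p^p)$, hence of order at most $2p$. If it vanished at $\eps$, then $1+K_0(\eps)$ would annihilate some $\phi\neq0$, and $R_0\phi$ would lie in the kernel of $H(\zeta+\eps)$. So it has no zeros, and by Hadamard's theorem its logarithm is a polynomial of degree at most $2p$. Near $\eps=0$ this logarithm equals $\sum_{l\ge p}(-1)^{l+1}l^{-1}\Tr K_0(\eps)^l$. Its coefficient of order $k>2p$ is $\gamma(0)$, which proves the claim.

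Since $\partial_aK_a=-K_aR_a$, the cyclicity of the trace and the Neumann series give
\begin{equation*}
\gamma'(a)=[\eps^k]\sum_{k/2\le l\le k}(-1)^l\Tr\big(R_aK_a(\eps)^l\big)=\frac1{k!}\Tr\partial_\zeta^k(H(\zeta)+a)^{-1}.
\end{equation*}
For $a>0$ we have $(H(\zeta)+a)^{-1}=\int_0^\infty e^{-a\tau}\pi_\zeta(h_\tau)\,d\tau$, and $\partial_\zeta^k\pi_\zeta(h_\tau)=i^k\pi_\zeta(y^kh_\tau)$. Integrating in $a$, with \eqref{eq:tracenorm} justifying the exchanges, we obtain
\begin{equation*}
0=k!\int_0^\infty\gamma'(a)\,da=i^k\int_0^\infty\Tr\pi_\zeta(y^kh_\tau)\,\frac{d\tau}\tau.
\end{equation*}
This holds for every real $\zeta$. Write $\varphi(y)=\int\hat\varphi(\zeta)e^{i\zeta y}d\zeta$, multiply by $\hat\varphi(\zeta)$ and integrate. As \eqref{eq:tracenorm} is uniform in $\zeta$, we get \eqref{eq:vanishing}.
\end{proof}

\begin{lemma}\label{lem:nonvanishing}
There is $\varphi\in C_c^\infty((0,\infty))$ for which the integral in \eqref{eq:vanishing} is not zero.
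\end{lemma}

\begin{proof}
Let $f$ be a Schwartz function on $\G$. Then $\pi(f)$ has a Schwartz kernel, and integrating it over the diagonal gives (see \cite[Section 4.2]{CG})
\begin{equation*}
\Tr\pi(f)=\int_{\R^r}\Big(\int_\h f(\exp Z)\,e^{i\kappa(\Ad_{\exp x}Z)}\,dZ\Big)dx
\end{equation*}
for a suitable normalization of $dZ$. The inner integral decays rapidly in $x$.

Assume that $f$ is supported in $\{y\ge y_0\}$ with $y_0>0$. By \eqref{eq:phase} the phase is quadratic in $x$, with Hessian $B_{Z_1}$. By Lemma~\ref{lem:form}, $|\det B_{Z_1}|^{-1}\le Cy_0^{-r}$ on the support of $f$, and the signature of $B_{Z_1}$ is constant on the half-space $\{y>0\}$ of $\kk$. Insert a factor $e^{-\eps|x|^2}$ and integrate first in $x$. The resulting Gaussian integral is bounded by $(2\pi)^{r/2}|\det B_{Z_1}|^{-1/2}$, so we can let $\eps\to0$. We find
\begin{equation*}
\Tr\pi(f)=c_2\int_\h f(\exp Z)\,|\det B_{Z_1}|^{-1/2}e^{i\Phi(Z)}\,dZ,\qquad\Phi(Z)\defeq\kappa(Z_3)-\tfrac12B_{Z_1}^{-1}(\beta_Z,\beta_Z),
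\end{equation*}
where $\beta_Z\defeq\kappa([\cdot,Z_2])\in(\R^r)^*$ and $c_2\ne0$ is a constant. The real function $\Phi$ is homogeneous of degree $3$.

The function $\mathcal N\defeq\int_0^\infty h_\tau\,d\tau/\tau$ is positive, continuous outside the origin, and homogeneous of degree $-Q$. The homogeneous dimension of $\h$ is $Q-r<Q$, so $\mathcal N\circ\exp$ is integrable on $\h\cap\{y\ge y_0\}$. Hence, for $\varphi\in C_c^\infty((0,\infty))$, the integral in \eqref{eq:vanishing} equals the absolutely convergent integral
\begin{equation*}
c_2\int_\h\varphi(y)\,y^k\,\mathcal N(\exp Z)\,|\det B_{Z_1}|^{-1/2}e^{i\Phi(Z)}\,dZ.
\end{equation*}
Take $\varphi(y)=\varphi_0(y/\lambda)$ with $0\le\varphi_0\not\equiv0$, and dilate $Z$ by $\lambda$. Up to a nonzero factor we obtain
\begin{equation*}
\int_\h\varphi_0(y)\,y^k\,\mathcal N(\exp Z)\,|\det B_{Z_1}|^{-1/2}e^{i\lambda^3\Phi(Z)}\,dZ.
\end{equation*}
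By dominated convergence this tends to a positive number as $\lambda\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:psi}]
It remains to treat the case \eqref{eq:onto}. By Lemmas~\ref{lem:vanishing} and~\ref{lem:nonvanishing}, there are $\zeta\in\C$ and $\phi\in L^2(\R^r)$ with $\|\phi\|=1$ and $H(\zeta)\phi=0$. By ellipticity $\phi$ is smooth, and the equation says that $\Psi\defeq e^{i\zeta y}\tilde\phi$ solves $L_0\Psi=0$ on $\G$. Since $y(\exp x)=0$ for $x\in\R^r$, we can write
\begin{equation*}
\psi(g)\defeq e^{i\zeta y(g)}\langle\pi(g)\phi,\phi\rangle=\int_{\R^r}\Psi(\exp(x)g)\,\overline{\phi(x)}\,dx.
\end{equation*}
This is a superposition of left translates of $\Psi$, which converges locally uniformly by the Cauchy--Schwarz inequality. So $L_0\psi=0$, and $\psi$ is smooth. Clearly $\psi(0)=1$ and $|\psi(g)|\le e^{|\zeta||g_1|}$. If $Y\in\g_3$ and $\kappa(Y)=1$, then $\pi(\exp tY)=e^{it}$ by \eqref{eq:phase}. This gives the remaining property in \eqref{eq:psi}.
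\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
Let $U$ and $v$ be given by Proposition~\ref{prop:family} on $\{\rho<2r_1\}\times(-2r_1,2r_1)$. Since $\WF(U)\subseteq\Lambda$, the distribution $U$ is an analytic function where $x\ne0$, and it can be restricted to $\{\lambda=r_1\}$. From $L^\lambda(f\circ D_\lambda)=\lambda^2(Lf)\circ D_\lambda$ we see that
\begin{equation*}
u\defeq r_1^{2-Q}\,U(\cdot,r_1)\circ D_{1/r_1}
\end{equation*}
is a fundamental solution of $L$.

Fix $x$ with $0<\rho=\rho(x)<r_1^2$. For $\rho/r_1\le\lambda\le r_1$, the last identity of Proposition~\ref{prop:family} reads
\begin{equation*}
\lambda\frac d{d\lambda}\Big(\lambda^{2-Q}U(D_{1/\lambda}x,\lambda)\Big)=-v(x).
\end{equation*}
Integrating between the two endpoints, we get
\begin{equation*}
u(x)=(\rho/r_1)^{2-Q}\,U\big(D_{r_1/\rho}x,\rho/r_1\big)+v(x)\log(\rho/r_1^2).
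\end{equation*}
This has the form \eqref{eq:main}. Any other fundamental solution differs from $u$ by an analytic function, by Theorem~\ref{thm:micro}. Since $Q\ge2$, analytic functions can be absorbed in the first term of \eqref{eq:main}.

Finally, $\Sph$ is a compact analytic hypersurface. Hence the Taylor series of $F$ in its first variable converges uniformly on $\Sph$ for small $\rho$. Together with the Taylor series of $v$, it gives a convergent expansion of the form \eqref{eq:ansatz} with analytic terms.
\end{proof}

We now assume that $\G$ is not fat, so that $Q\ge4$, and take $d,Y,\eta,\psi$ from Proposition~\ref{prop:psi}. Let $\mathfrak s$ be a graded complement of $\R Y$ in $\g$. The map $(t,z)\mapsto\exp(tY)\exp z$ is a polynomial diffeomorphism from $\R\times\mathfrak s$ to $\G$, with polynomial inverse, compatible with the dilations. We use $(t,z)$ as coordinates, while integrals are still taken with respect to the Haar measure. The variable $t$ has weight $d\ge2$. The field $\partial_t$ is right-invariant, so the coefficients of the $\hat X_i$ do not depend on $t$.

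Let $|z|\defeq(\sum_j|z_j|^{2s!/j})^{1/(2s!)}$, where $z_j\in\g_j$ are the components of $z$. By \eqref{eq:psi} and \eqref{eq:interior}, for $\lambda\ge1$ the functions $\psi_\lambda\defeq\psi\circ D_\lambda$ satisfy
\begin{equation}\label{eq:psilambda}
L_0\psi_\lambda=0,\qquad\psi_\lambda(t,0)=e^{i\lambda^dt},\qquad|\psi_\lambda|+\sum_i|\hat X_i\psi_\lambda|\le e^{C\lambda(1+|z|)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:carnot}]
The implication (3)$\Rightarrow$(1) is contained in Theorem~\ref{thm:micro}, and (1)$\Rightarrow$(2) is trivial. Suppose that (2) holds and (3) fails. Fix $\chi\in C_c^\infty$ equal to $1$ near the origin. We have $\chi\psi_\lambda=L_0(\chi\psi_\lambda)*\Gamma$. The function $L_0(\chi\psi_\lambda)$ is bounded by $e^{C\lambda}$, and it is supported in a fixed compact set which does not contain the origin. The analyticity of $\Gamma$ then gives
\begin{equation*}
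\lambda^{dj}=|\partial_t^j\psi_\lambda(0)|\le C^{j+1}j!\,e^{C\lambda}\qquad\text{for all }j\ge0,\ \lambda\ge1.
\end{equation*}
Since $d\ge2$, this is false for $\lambda=j$ large.
\end{proof}

For Theorem~\ref{thm:divergence} we need a lower bound for the first variation of $\Gamma$. When $N$ is a multiple of $s!$, the function $W_N\defeq|z|^{2N}$ belongs to $\Pol_{2N}$ and does not depend on $t$. By Lemma~\ref{lem:inverse} there is $F_N\in\K_{2N+4-Q}$ with $L_0F_N=W_N\Gamma$.

\begin{lemma}\label{lem:variation}
There is $C>0$ such that $\|F_N\|_*\ge C^{-N}N^N$ for every large multiple $N$ of $s!$.
\end{lemma}

\begin{proof}
All constants below are independent of $N$. On the axis $\{z=0\}$ consider the measure
\begin{equation*}
\mu\defeq4^{-N}\sum_{0\le j\le2N}(-1)^j\binom{2N}j\delta_{t=j/(2N)}.
\end{equation*}
It has total variation $1$, it is supported in $\{0\le t\le1\}$, and $\int e^{2\pi iNt}d\mu=1$. The convolution $(\mu\star f)(t,z)\defeq\int f(t-t',z)\,d\mu(t')$ is a finite difference of order $2N$ in $t$. It commutes with $L_0$ and with the multiplication by $W_N$, and it annihilates $\Pol_\nu$ for $\nu<4N$. Put
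\begin{equation*}
\Gamma_\mu\defeq\mu\star\Gamma,\qquad f\defeq\mu\star F_N,\qquad\text{so that}\qquad L_0\Gamma_\mu=\mu,\qquad L_0f=W_N\Gamma_\mu.
\end{equation*}

The measure $\mu$ is the convolution of a normalized second difference with a measure of total variation $1$. Since $\partial_t^2\Gamma$ is homogeneous of degree $2-Q-2d\le-Q-2$, we have
\begin{equation}\label{eq:tail}
|\Gamma_\mu|\le C\rho^{-Q-2}\qquad\text{for }\rho\ge C.
\end{equation}
In particular $\Gamma_\mu\in L^1(\G)$. Testing $L_0\Gamma_\mu=\mu$ against $\varphi$ times a large cutoff, we deduce that
\begin{equation}\label{eq:green}
\int\varphi\,d\mu=\int_\G\Gamma_\mu\,L_0\varphi
\end{equation}
for every $\varphi\in C^2(\G)$ such that $\varphi$, $\hat X_i\varphi$ and $L_0\varphi$ are bounded. We apply \eqref{eq:green} to two functions.

First take $\varphi=f$. For $N$ large, $F_N$ is of class $C^2$. The function $\partial_t^{2N}F_N$ is homogeneous of degree $2N+4-Q-2Nd\le-2N$, so $f$ and its derivatives along the $\hat X_i$ tend to zero at infinity. Moreover $f$ does not change if we add to $F_N$ a polynomial of the same degree. Therefore
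\begin{equation}\label{eq:upper}
\int_\G|z|^{2N}\Gamma_\mu^2=\int f\,d\mu\le\inf_{P\in\Pol_{2N+4-Q}}\ \sup_{|t|\le1}|(F_N+P)(t,0)|\le C^N\|F_N\|_*.
\end{equation}

Next take $\varphi=\chi\psi_\lambda$, with $\lambda\defeq(2\pi N)^{1/d}\le C\sqrt N$. Here $\chi(z)\defeq\chi_0(D_{1/\sqrt N}z)$, where $\chi_0$ is smooth, equals $1$ for $|z|\le1$ and vanishes for $|z|\ge2$. The functions $\hat X_i\chi$ and $L_0\chi$ are bounded uniformly in $N$. By \eqref{eq:psilambda}, $L_0\varphi$ is supported in $\{\sqrt N\le|z|\le2\sqrt N\}$ and bounded by $e^{C_1N}$, while $\int\varphi\,d\mu=1$. Hence
\begin{equation*}
\int_{|z|\ge\sqrt N}|\Gamma_\mu|\ge e^{-C_1N}.
\end{equation*}
By \eqref{eq:tail}, for $N$ large the region $\{\rho\ge e^{C_1N}\}$ contributes at most $\frac12e^{-C_1N}$ to this integral. Its complement has volume at most $Ce^{QC_1N}$. The Cauchy--Schwarz inequality then gives
\begin{equation*}
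\int_\G|z|^{2N}\Gamma_\mu^2\ge N^N\int_{|z|\ge\sqrt N}\Gamma_\mu^2\ge N^Ne^{-CN}.
\end{equation*}
Comparing with \eqref{eq:upper}, we obtain the statement.
\end{proof}

The conclusion follows the classical scheme, due to Poincar\'e and Siegel, for proving that a formal series is generically divergent.

\begin{proof}[Proof of Theorem~\ref{thm:divergence}]
For $V\in\mathcal B_r$, let $u_\ell(V)$ be the class modulo polynomials of the $\ell$-th term of \eqref{eq:recursion} for the operator $L-V$. By Proposition~\ref{prop:asymptotic}, the map $V\mapsto\|u_\ell(V)\|_*$ is continuous. Moreover $\|u_\ell(V)\|_*$ is a lower bound for the norm of the $\ell$-th term of any fundamental solution of $L-V$, also after the addition of a polynomial. By Baire's theorem it suffices to find $c_0>0$ such that, for every $j$, the open set
\begin{equation*}
\mathcal U_j\defeq\big\{V\in\mathcal B_r:\ \|u_\ell(V)\|_*>c_0^{\,\ell}\sqrt{\ell!}\ \text{ for some }\ell\ge j\big\}
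\end{equation*}
is dense.

Fix $V\in\mathcal B_r$, let $N$ be a large multiple of $s!$, and put $\ell\defeq2N+2$. Replacing $V$ by $V+aW_N$ leaves the first $\ell-1$ equations in \eqref{eq:recursion} unchanged, and it adds $aW_N\Gamma$ to the right-hand side of the $\ell$-th one. Thus, modulo polynomials,
\begin{equation*}
u_\ell(V+aW_N)=u_\ell(V)+aF_N.
\end{equation*}
Since $W_N$ is a power of the fixed polynomial $W_{s!}$, we have $\|W_N\|_r\le C_2^N$. Choose $a\defeq N^{-1}C_2^{-N}$, so that $\|aW_N\|_r\le1/N$. By Lemma~\ref{lem:variation},
\begin{equation*}
\|u_\ell(V)\|_*+\|u_\ell(V+aW_N)\|_*\ge N^{-1}(CC_2)^{-N}N^N>2c_0^{\,\ell}\sqrt{\ell!},
\end{equation*}
where $c_0>0$ does not depend on $N$ or $V$. So, for $N$ large, one of $V$ and $V+aW_N$ belongs to $\mathcal U_j$. Letting $N\to\infty$, we conclude that $V$ is in the closure of $\mathcal U_j$.
\end{proof}

\begin{thebibliography}{99}

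\bibitem{AHS} J. Avron, I. Herbst and B. Simon, \emph{Schr\"odinger operators with magnetic fields. I. General interactions}, Duke Math. J. 45 (1978), 847--883.

\bibitem{BG} M. S. Baouendi and C. Goulaouic, \emph{Nonanalytic-hypoellipticity for some degenerate elliptic operators}, Bull. Amer. Math. Soc. 78 (1972), 483--486.

\bibitem{BealsGreiner} R. Beals and P. Greiner, \emph{Calculus on Heisenberg manifolds}, Ann. of Math. Stud. 119, Princeton University Press, 1988.

\bibitem{Bellaiche} A. Bella\"iche, \emph{The tangent space in sub-Riemannian geometry}, in: Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996, 1--78.

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, 2007.

\bibitem{CHL} S. Chanillo, B. Helffer and A. Laptev, \emph{Nonlinear eigenvalues and analytic hypoellipticity}, J. Funct. Anal. 209 (2004), 425--443.

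\bibitem{Christ} M. Christ, \emph{Analytic hypoellipticity, representations of nilpotent groups, and a nonlinear eigenvalue problem}, Duke Math. J. 72 (1993), 595--639.

\bibitem{CG} L. Corwin and F. P. Greenleaf, \emph{Representations of nilpotent Lie groups and their applications. Part I}, Cambridge University Press, 1990.

\bibitem{vEY} E. van Erp and R. Yuncken, \emph{A groupoid approach to pseudodifferential calculi}, J. Reine Angew. Math. 756 (2019), 151--182.

\bibitem{Folland} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975), 161--207.

\bibitem{FG} F. Franceschini and F. Glaudo, \emph{Expansion of the fundamental solution of a second-order elliptic operator with analytic coefficients}, arXiv:2110.15104.

\bibitem{Geller} D. Geller, \emph{Analytic pseudodifferential operators for the Heisenberg group and local solvability}, Math. Notes 37, Princeton University Press, 1990.

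\bibitem{Helffer} B. Helffer, \emph{Conditions n\'ecessaires d'hypoanalyticit\'e pour des op\'erateurs invariants \`a gauche homog\`enes sur un groupe nilpotent gradu\'e}, J. Differential Equations 44 (1982), 460--481.

\bibitem{HRW} B. Helffer, D. Robert and X. P. Wang, \emph{Semiclassical analysis of a nonlinear eigenvalue problem and nonanalytic hypoellipticity}, St. Petersburg Math. J. 16 (2005), 285--296.

\bibitem{Hormander67} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

\bibitem{HormanderI} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{John} F. John, \emph{The fundamental solution of linear elliptic differential equations with analytic coefficients}, Comm. Pure Appl. Math. 3 (1950), 273--304.

\bibitem{Kodaira} K. Kodaira, \emph{Harmonic fields in Riemannian manifolds (generalized potential theory)}, Ann. of Math. 50 (1949), 587--665.

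\bibitem{Metivier80} G. M\'etivier, \emph{Hypoellipticit\'e analytique sur des groupes nilpotents de rang 2}, Duke Math. J. 47 (1980), 195--221.

\bibitem{Metivier81} G. M\'etivier, \emph{Analytic hypoellipticity for operators with multiple characteristics}, Comm. Partial Differential Equations 6 (1981), 1--90.

\bibitem{PR} Pham The Lai and D. Robert, \emph{Sur un probl\`eme aux valeurs propres non lin\'eaire}, Israel J. Math. 36 (1980), 169--186.

\bibitem{Rothschild} L. P. Rothschild, \emph{Analyticity of solutions of partial differential equations on nilpotent Lie groups}, in: Lie group representations III, Lecture Notes in Math. 1077, Springer, 1984.

\bibitem{Simon} B. Simon, \emph{Trace ideals and their applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem{Sjostrand} J. Sj\"ostrand, \emph{Analytic wavefront sets and operators with multiple characteristics}, Hokkaido Math. J. 12 (1983), 392--433.

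\bibitem{Tartakoff} D. S. Tartakoff, \emph{The local real analyticity of solutions to $\square_b$ and the $\bar\partial$-Neumann problem}, Acta Math. 145 (1980), 177--204.

\bibitem{Treves} F. Treves, \emph{Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem}, Comm. Partial Differential Equations 3 (1978), 475--642.

\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
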